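\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Un}{\mathrm{U}}
\newcommand{\Sy}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Mob}{\mathrm{Mob}}
\newcommand{\Dil}{\mathrm{Dil}}
\newcommand{\Conf}{\mathrm{Conf}}
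\newcommand{\Map}{\mathrm{Map}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator*{\colim}{colim}

\title{Cyclic structures on little discs operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine which little discs operads admit a cyclic structure, strictly or up to coherent homotopy. The operad $E_n$, $n\geq 1$, admits one if and only if $n=1$ or $n=3$. More generally, for a closed connected subgroup $H\subseteq\SO(n)$, the operad of $H$-framed discs admits one if and only if $H$ is the isotropy group of a transitive linear action on $S^n$, and it then has a strict one-coloured cyclic model. These results hold with or without constants. The main step extracts a spherical fibration from an arbitrary cyclic structure; for $E_n$, this fibration exhibits $S^n$ as a loop space. Finally, for $n\geq 3$, we find all primes $p$ at which the completion of $E_n$ is cyclic.
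\end{abstract}

\section*{Introduction}

A cyclic structure on an operad, in the sense of Getzler and Kapranov \cite{GK}, lets the output of an operation trade places with its inputs. It is the structure needed to speak of invariant bilinear forms on algebras. In categorical and geometric examples, its axioms often hold only weakly. Curien and Obradovi\'c \cite{CO} gave coherence conditions for cyclic operads whose axioms hold up to isomorphism, and Doherty and Hackney \cite{DH} compared the models for those whose axioms hold up to coherent homotopy. These foundations give a precise meaning to an existence question: which operads become cyclic once the axioms are relaxed? In this paper, we answer it for the operads of little discs.

Three things were known. The operad $E_1$ is equivalent to the associative operad, which is cyclic. For even $n$, the operad $E_n$ is not cyclic, because its homology is not \cite[Proposition 3.18]{GK}. And Budney \cite{Bud}, settling a conjecture of Salvatore, showed that the operad of $\SO(n)$-framed discs is equivalent to a cyclic operad for every $n$. For odd $n\geq 3$, the homology of $E_n$ is a regrading of the Poisson operad, which is cyclic, so the argument of \cite{GK} gives nothing. To our knowledge, none of these odd cases had been decided.

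We prove that \emph{$E_n$ is cyclic up to homotopy if and only if $n=1$ or $n=3$}. This is one case of a classification that covers all connected structure groups $H\subseteq\SO(n)$: \emph{the operad of $H$-framed discs is cyclic up to homotopy if and only if $H$ is the isotropy group of a transitive linear action on $S^n$}. The answer is therefore the list of Montgomery, Samelson and Borel \cite{MS,Bor}, including its three exceptional members in dimensions $6$, $7$ and $15$. In each positive case we construct a strict model, and in each negative case we exclude all weak ones. We also solve the problem for $E_n$ one prime at a time. For instance, $E_7$ is cyclic at $p$ exactly when $p\equiv 1 \pmod 4$.

The models are obtained from Budney's operad of conformal balls, by replacing the M\"obius group with a group of paths in it. For $n=3$, they explain the action of $k+1$ letters on the space of $k$ points in $\R^3$ that comes from the group structure of $S^3$. This action was already known one arity at a time; see Early and Reiner \cite{ER}.

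Most of the paper is devoted to the converse. We regard a cyclic operad as a module over its underlying operad, a point of view developed by Willwacher \cite{Wil}, and we keep only the maps that forget entries. Seen from any one of its entries, an operation is a configuration of points in $\R^n$. We show that these copies of $\R^n$ fit together as the charts of an $n$-sphere. An argument modelled on Quillen's Theorem B \cite{Qui} then produces a fibration $S^n\to BH\to B$. When $H$ is trivial, it makes $S^n$ a loop space. In general, $\Omega B$ is a finite loop space that acts transitively on $S^n$ in the homotopical sense. It need not be a Lie group, so the classical list cannot be applied. We recover the list from the theory of $p$-compact groups of Dwyer and Wilkerson \cite{DW1,DW2} and the classification of $2$-compact groups \cite{AG}.

\paragraph{Layout.} Section \ref{s1} contains the definitions and the statements. In Section \ref{s2}, we build the cyclic models. In Section \ref{s3}, three reductions lead from a cyclic structure to a spherical fibration. In Section \ref{s4}, we find the groups for which such a fibration exists and complete the classification. Section \ref{s5} treats completions.

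\paragraph{Notation and conventions.} \emph{About spaces.} Spaces are compactly generated, and we pass to singular complexes whenever a construction requires it. From Section \ref{s3} on, limits, colimits and fibres are homotopical. We write $Y_{hH}$ for homotopy orbits and $Y^\wedge_p$ for the $p$-completion of \cite{BK}. For a finite set $L$, the space of injections $L\to\R^n$ is $\Conf_L$. The poset of non-empty finite subsets of a set $I$ is $\cP(I)$. Throughout, $n$ is a positive integer.

\emph{About representations.} For a real representation $\rho$, we write $S(\rho)$ for its unit sphere, $S^\rho$ for the unreduced suspension of $S(\rho)$, and $\rho^A$ for the subspace fixed by a subgroup $A$. The weights of $\rho$ are those of its complexification.

\section{Cyclic operads and operads of discs}\label{s1}

\subsection{Cyclic operads}
We use the entries-only presentation recalled in \cite[\S 1.1]{CO}, with units and with colours as in \cite{DCH,DH}.

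\begin{defn}
A \emph{cyclic operad} $\cO$ consists of a set of colours with an involution $c\mapsto c^\dagger$, and of a space $\cO((c_k)_{k\in K})$ for every non-empty finite family of colours, functorial in bijections of the set $K$ of \emph{entries}. Two operations can be composed along entries $x,y$ with $c_y=c_x^\dagger$, provided that at least one entry remains. There are units $\mathit{id}_c\in\cO(c^\dagger,c)$, and transposing the entries of $\mathit{id}_c$ gives $\mathit{id}_{c^\dagger}$. The compositions are associative, commutative, equivariant and unital.

The \emph{underlying operad} $F\cO$ is given by $F\cO(c_1,\dots,c_k;c)=\cO(c^\dagger,c_1,\dots,c_k)$.
\end{defn}

A map of coloured operads is an \emph{equivalence} if it is a weak equivalence on all spaces of operations and is essentially surjective on the homotopy categories of unary operations. A map of cyclic operads is an equivalence if its underlying map is one.

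\begin{defn}
An operad is \emph{homotopy cyclic} if it is connected by a zigzag of equivalences to $F\cO$, for some cyclic operad $\cO$.
\end{defn}

By \cite[Theorems B and D]{DH}, simplicial cyclic operads are Quillen equivalent to cyclic quasi-operads and to complete cyclic dendroidal Segal spaces. So the definition covers all cyclic structures whose axioms hold up to coherent homotopy.

\subsection{Operads of discs}
Let $\Mob$ be the connected Lie group of orientation-preserving M\"obius transformations of $S^n$. Fix $o\in S^n$, with stabilizer $\SO(n)\subset\SO(n+1)\subset\Mob$, and let $D$ be the closed hemisphere centred at $o$. Stereographic projection from $-o$ identifies $D$ with the unit disc of $\R^n$. Let $\Dil\subset\Mob$ be the contractible group of maps $x\mapsto tx+v$, with $t>0$ and $v\in\R^n$.

For a topological group $\Gamma$ with a homomorphism to $\Mob$, set
\[
\cD(\Gamma)(k)=\{(g_1,\dots,g_k)\in\Gamma^k \mid \text{the discs $g_iD$ lie in $D$ and have disjoint interiors}\}.
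\]
This is an operad, in which $\circ_i$ replaces $g_i$ by $(g_ih_1,\dots,g_ih_l)$. The little discs operad is $E_n=\cD(\Dil)$. For a homomorphism $\rho:H\to\SO(n)$, the operad of \emph{$H$-framed discs} \cite{SW} is $E_n^H=\cD(\Dil\rtimes H)$. It has one constant, that is, one operation without inputs. Deleting this constant gives the \emph{constant-free} operad $\overline{E}{}_n^H$.

\subsection{The classification theorem}

\begin{thm}[Classification Theorem]\label{main}
For a closed connected subgroup $H\subseteq\SO(n)$, the following are equivalent:
\begin{itemize}
\item[(a)] $E_n^H$ is homotopy cyclic;
\item[(b)] $\overline{E}{}_n^H$ is homotopy cyclic;
\item[(c)] $E_n^H$ is weakly equivalent to the underlying operad of a one-coloured topological cyclic operad;
\item[(d)] $H$ is the stabilizer of $o$ in a closed connected subgroup $G\subseteq\SO(n+1)$ that is transitive on $S^n$;
\item[(e)] $H$ is conjugate in $\mathrm{O}(n)$ to one of the groups in the following table.
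\end{itemize}
\begin{center}
{\upshape\small
\begin{tabular}{llll}
\toprule
$n$ & $H$ & $\R^n$ & $G$\\
\midrule
any & $\SO(n)$ & $\R^n$ & $\SO(n+1)$\\
$2r+1$, $r\geq1$ & $\SU(r)$, $\Un(r)$ & $\C^r\oplus\R$ & $\SU(r+1)$, $\Un(r+1)$\\
$4r-1$, $r\geq2$ & $\Sy(r-1)\cdot Z$, for $Z=1,\Un(1),\Sy(1)$ & $\HH^{r-1}\oplus\mathrm{Im}\,\HH$ & $\Sy(r)\cdot Z$\\
$6$ & $\SU(3)$ & $\C^3$ & $G_2$\\
$7$ & $G_2$ & $\R^7$ & $\Spin(7)$\\
$15$ & $\Spin(7)$ & $\R^7\oplus\R^8$ & $\Spin(9)$\\
\bottomrule
\end{tabular}}
\end{center}
Here $Z$ acts on $\HH^{r-1}$ by right multiplication and on $\mathrm{Im}\,\HH$ by conjugation.
\end{thm}

The trivial group occurs in the table only as $\SO(1)$ and $\SU(1)$.

\begin{cor}\label{unframed}
The operad $E_n$, with or without its constant, is homotopy cyclic if and only if $n=1$ or $n=3$.
\end{cor}

Completion with respect to $\F_p$ or $\Q$ is a lax symmetric monoidal functor \cite[I.7.2]{BK}, so it can be applied to operads and to cyclic operads.

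\begin{thm}\label{local}
Let $n\geq3$.
\begin{itemize}
\item[1.] The $p$-completion of $E_n$ is homotopy cyclic if and only if $n=2m-1$, where $m$ divides $p-1$ if $p$ is odd, and $m=2$ if $p=2$.
\item[2.] The rationalization of $E_n$ is homotopy cyclic if and only if $n$ is odd.
\end{itemize}
\end{thm}

\section{Cyclic models}\label{s2}

In this section, $G$ is a topological group with a homomorphism $\sigma:G\to\SO(n+1)$. The construction adapts the one given in \cite{Bud} for the group $\Mob$.

\subsection{The definition}
Let $\widetilde G$ be the group of pairs $(g,\gamma)$, where $g\in G$ and $\gamma:[0,1]\to\Mob$ is a path starting at $\sigma(g)$, with pointwise multiplication. It acts on $S^n$ through $\gamma(1)$. The homomorphism $\widetilde G\to\Mob$ is a surjective fibration, and the inclusion $G\subseteq\widetilde G$ of constant paths is a homotopy equivalence.

The space of closed round discs in $S^n$ is a homogeneous space of $\Mob$. It deformation retracts onto the space of hemispheres, which is $S^n$. So $g\mapsto gD$ is a surjective fibration from $\widetilde G$ to the space of round discs. Its fibre is the stabilizer $\widetilde H$ of $D$, and
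\begin{equation}\label{stab}
\widetilde H\simeq \mathrm{hofib}(G\to S^n,\ g\mapsto go)\simeq\Omega(S^n_{hG}).
\end{equation}

Write $D_+=D$, and let $D_-$ be the opposite hemisphere. We treat two situations together.
\begin{itemize}
\item[$\diamond$] There are two colours $+$ and $-$, exchanged by $\dagger$, and $\tau=1\in G$.
\item[$\diamond$] There is one colour $+$, and we are given $\tau\in G$ with $\tau^2=1$ and $\tau o=-o$.
\end{itemize}
In both, $\tau^2=1$, and $\tau D_{c^\dagger}$ is the hemisphere opposite to $D_c$. Set
\[
\cO_G((c_k)_{k\in K})=\widetilde G\,\backslash\,\{(g_k)\in\widetilde G^K\mid\text{the discs $g_kD_{c_k}$ have disjoint interiors}\}.
\]
By normalizing any one coordinate, we regard this quotient as a subspace of a power of $\widetilde G$. To compose $[g_k]$ and $[h_l]$ along $x$ and $y$, choose representatives with
\begin{equation}\label{glue}
h_y=g_x\tau,
\end{equation}
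and take the family of all remaining coordinates. The disc of the entry $y$ is then complementary to the disc of the entry $x$. So the other discs of $[h_l]$ lie inside $g_xD_{c_x}$, and the result is an operation.

\begin{lem}
With the units $\mathit{id}_c=[\tau,1]$, these data form a cyclic operad. Its underlying operad is $\cD(\widetilde G)$ in the one-coloured case, and is equivalent to $\cD(\widetilde G)$ in the two-coloured case.
\end{lem}
\begin{proof}
Since $\tau^2=1$, the relation \eqref{glue} is symmetric, and $[\tau,1]=[1,\tau]$. Given a tree of operations, we can choose representatives that satisfy \eqref{glue} along every edge, uniquely up to one simultaneous left translation. The composite is the family of coordinates at the free entries. This description uses neither an order nor an orientation of the edges, which gives associativity, commutativity and equivariance. Composing with $[\tau,1]=[g_x\tau,g_x]$ at $x$ changes nothing.

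For an operation of $F\cO_G$ with all colours $+$, normalize the coordinate of the output to $\tau$. The other coordinates form an element of $\cD(\widetilde G)$, and \eqref{glue} gives the composition of that operad. In the two-coloured case, any $g\in\widetilde G$ with $gD_-=D_+$ is an isomorphism between the two colours.
\end{proof}

\subsection{The comparison with framed discs}

\begin{prop}\label{compare}
Let $H\subseteq G$ be a subgroup that fixes $o$. There are maps of operads
\[
E_n^H\longleftarrow\cD(\Gamma)\longrightarrow\cD(\widetilde G),
\]
of which the left one is a weak equivalence. If the inclusion $H\to\widetilde H$ is a weak equivalence, or a homology equivalence with coefficients in a field, then so is the right one in every arity.
\end{prop}
\begin{proof}
Let $\Gamma\subseteq\widetilde G$ consist of the pairs $(h,\gamma)$ with $h\in H$ and $\gamma(t)\in\Dil\cdot\sigma(h)$ for all $t$. This is a subgroup, because $\SO(n)$ normalizes $\Dil$. The homomorphism $\Gamma\to\Dil\rtimes H$ given by $(h,\gamma)\mapsto(\gamma(1)\sigma(h)^{-1},h)$ is a fibration with contractible fibre $\Omega\Dil$. It induces the left map, and the inclusion of $\Gamma$ induces the right one.

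In arity $k$, each of the three operads fibres over $E_n(k)$, by recording the discs $g_iD$. The fibre is the $k$-th power of the stabilizer of $D$. The three stabilizers are $H$, $\Omega\Dil\rtimes H$ and $\widetilde H$. The claims follow by comparing the fibrations.
\end{proof}

\begin{cor}\label{exists}
Condition (d) of Theorem \ref{main} implies condition (c).
\end{cor}
\begin{proof}
The group $G$ contains a circle, hence an element of order two. This element has an eigenvector with eigenvalue $-1$. By transitivity, a conjugate $\tau$ of it satisfies $\tau o=-o$. The map $G\to S^n$ is a bundle with fibre $H$, so $H\to\widetilde H$ is a weak equivalence by \eqref{stab}. Now apply Proposition \ref{compare}.
\end{proof}

\begin{example}
For the unit quaternions $G=S^3$ acting on $\HH$ by left multiplication, and $\tau=-1$, we obtain a one-coloured cyclic model of $E_3$.
\end{example}

\section{The spherical fibration of a cyclic structure}\label{s3}

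In this section, $n\geq2$, $H$ is a compact connected Lie group, and $\rho:H\to\SO(n)$ is a representation.

\begin{defn}\label{spherical}
The representation $\rho$ is \emph{spherical} if there is a map $BH\to B$ to a connected space such that the first projection $BH\times_BBH\to BH$ is equivalent, over $BH$, to $(S^\rho)_{hH}\to BH$.
\end{defn}

In particular, the fibre of $BH\to B$ is then $S^n$. If $H$ is trivial, the condition says that $S^n\simeq\Omega B$.

\begin{thm}\label{fibration}
If $E_n^H$ or $\overline{E}{}_n^H$ is homotopy cyclic, then $\rho$ is spherical.
\end{thm}

The theorem is the combination of Propositions \ref{red1}, \ref{red2} and \ref{red3} below.

\subsection{The first reduction: restoring the constant}

\begin{prop}\label{red1}
For every $n\geq 1$, the operad $E_n^H$ is homotopy cyclic if and only if $\overline{E}{}_n^H$ is.
\end{prop}
\begin{proof}
Deleting the operations with one entry from a cyclic operad leaves a cyclic operad. This proves one direction.

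For the other, let $\mathsf{Op}$ and $\mathsf{Cyc}$ be the presentable $\infty$-categories of operads and of cyclic operads \cite{DCH}. The functor $F$ has a left adjoint $F_!$ and a right adjoint $F_*$, described in \cite[\S 3]{DCH} and \cite[\S 2]{DH}. The colours of $F_*Q$ are pairs of colours of $Q$, and its spaces of operations are products of spaces of operations of $Q$, with one factor for each entry. Its category of unary operations is $Q_1\times Q_1^{\mathit{op}}$, where $Q_1$ is that of $Q$. By their explicit descriptions, all three functors preserve equivalences. They therefore remain adjoint as functors between $\mathsf{Cyc}$ and $\mathsf{Op}$.

Call an operad \emph{local} if each colour has a contractible space of constants and all unary operations are invertible up to homotopy. Call $\cO$ local if $F\cO$ is. Each of the two conditions is locality with respect to one map of $\mathsf{Op}$, or to its image under $F_!$. So both $\mathsf{Op}$ and $\mathsf{Cyc}$ have reflections $\Lambda$ onto their local objects. If $Q$ is local, so is $F_*Q$, and
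\[
\Map(F\Lambda\cO,Q)\simeq\Map(\Lambda\cO,F_*Q)\simeq\Map(\cO,F_*Q)\simeq\Map(F\cO,Q).
\]
Hence $F\Lambda\cO\simeq\Lambda F\cO$, and it suffices to show that $\Lambda\overline{E}{}_n^H\simeq E_n^H$.

The operad $E_n^H$ is local. Horel, Krannich and Kupers \cite[Theorems 1.4 and 2.1]{HKK} show that
\[
\Map(E_n^H,Q)\longrightarrow\Map(\overline{E}{}_n^H,Q)
\]
is an equivalence under a hypothesis on $Q$. Their proof uses this hypothesis only to ensure that every non-unital associative algebra $(c,\mu)$ in $Q$ has a quasi-unit, that is, a constant $u$ such that $\mu(u,-)$ and $\mu(-,u)$ are homotopic to the identity. In a local operad, every constant $u$ of colour $c$ is a quasi-unit. Indeed, $\mu(u,u)\simeq u$, so the two unary operations are idempotent up to homotopy, and they are also invertible.
\end{proof}

\subsection{The second reduction: from operations to configurations}

Fix an infinite set $J$. We write $L\cup i$ for $L\cup\{i\}$, and similarly omit other braces.

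\begin{prop}\label{red2}
If $E_n^H$ is homotopy cyclic, there is a diagram of spaces $M$ on $\cP(J)^{\mathit{op}}$ with the following property.
\begin{itemize}
\item[{\upshape\texttt{(R)}}] For every $i\in J$, the diagram $L\mapsto M(L\cup i)$, indexed by all finite subsets $L\subset J\setminus i$, is equivalent to the diagram $L\mapsto(\Conf_L)_{hH}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $F\cO\simeq E_n^H$. Let $\cC$ be the category of unary operations of $F\cO$, and let $\kappa(c)$ be the contractible space of constants of colour $c$. The space $\cO((c_k)_{k\in K})$ is a contravariant functor $\cO_K$ on $\cC^K$, and $\kappa$ is covariant on $\cC$. Define $M(K)$ to be the two-sided bar construction
\[
M(K)=\mathrm{Bar}(\cO_K,\cC^K,\kappa^K).
\]
A simplex consists of an operation together with, for each entry, a string of unary operations and a constant. For $K'\subseteq K$, the map $M(K)\to M(K')$ composes the strings and constants indexed by $K\setminus K'$ into the operation. By associativity, these maps are simplicial and functorial.

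Fix $i$, and consider only the sets $K=L\cup i$. Omitting the constant at the entry $i$ is a natural weak equivalence. Transposition of entries identifies $\cC^{\mathit{op}}$ with $\cC$. So, reading $i$ as the output, we get
\[
M(L\cup i)\simeq\colim_{c\in\cC}\ \mathrm{Bar}\big(F\cO(-;c),\cC^L,\kappa^L\big),
\]
naturally in $L$. The right-hand side depends only on the operad $F\cO$, and it is invariant under equivalences of operads. We may thus compute it for $E_n^H$. There, the inclusion $H\to E_n^H(1)$ is an equivalence of monoids, and $H^L$ acts freely on $E_n^H(L)$ with quotient $E_n(L)$. Taking the centres of the discs identifies $E_n(L)$ with $\Conf_L$ up to equivalence, naturally in $L$ and $H$-equivariantly.
\end{proof}

We refer to the use of \texttt{(R)} for a given $i$ as \emph{rooting at $i$}. No compatibility between the equivalences for different roots is assumed.

\subsection{The third reduction: assembling the sphere}

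By \cite{FN}, the map $\Conf_{S\cup0}\to\Conf_S$ that forgets an extra point $0$ is a fibration. Its fibre over $x$ is $\R^n\setminus x(S)$. We need two further facts on configurations.

\begin{lem}\label{conf}
\begin{itemize}
\item[1.] If $I$ is infinite, then $\colim_{L\in\cP(I)^{\mathit{op}}}\Conf_L$ is contractible.
\item[2.] If $x\in\Conf_L$ and $|L|\geq2$, then $\colim_{S\in\cP(L)^{\mathit{op}}}(\R^n\setminus x(S))$ is contractible.
\end{itemize}
\end{lem}
\begin{proof}
(1) Write $C(I)$ for the colimit. It is the filtered colimit of the non-empty spaces $C(I_0)$, for $I_0\in\cP(I)$. So it suffices to show that $C(I_0)\to C(I_0\cup j)$ is null-homotopic for $j\notin I_0$. Choose a non-surjective embedding $\R^n\to\R^n$ isotopic to the identity, and a point outside its image. Applying the embedding and placing $j$ at that point gives maps $\Conf_L\to\Conf_{L\cup j}$. They are natural in $L$, and are sections of the forgetful maps up to a natural homotopy. Hence our map factors, up to homotopy, through the colimit over the subsets of $I_0\cup j$ that contain $j$. That colimit is $\Conf_{\{j\}}\simeq *$.

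(2) The open sets $\R^n\setminus x(l)$, for $l\in L$, cover $\R^n$, and the diagram consists of their intersections. Its colimit is therefore $\R^n$.
\end{proof}

\begin{prop}\label{red3}
If a diagram $M$ satisfies {\upshape\texttt{(R)}}, then $\rho$ is spherical.
\end{prop}
\begin{proof}
Choose distinct elements $0,1,2\in J$, and let $I=J\setminus0$. Set
\[
X=\colim_{K\in\cP(I)^{\mathit{op}}}M(K\cup0),\qquad B=\colim_{K\in\cP(I)^{\mathit{op}}}M(K),
\]
and let $\pi:X\to B$ forget $0$. The space $B$ is connected.

\emph{Step 1: the total space.} Root at $0$. Homotopy orbits commute with colimits, so $X\to M(0)$ is an equivalence by Lemma \ref{conf}(1). Moreover, every map $M(i,j)\to M(i)$ is an equivalence, by rooting at $i$. It follows that $M(1,0)\to X$ is an equivalence. We obtain equivalences over $B$
\begin{equation}\label{zigzag}
X\longleftarrow M(1,0)\longrightarrow M(1)\longleftarrow M(1,2).
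\end{equation}

\emph{Step 2: a formula for $\pi$.} Let $\cB\to\cP(I)$ and $\cX\to\cP(I)$ be the right fibrations classified by $M$ and by $M(-\cup0)$. Their classifying spaces are $B$ and $X$ \cite[3.3.4.6]{HTT}, and $\pi$ is induced by a functor $q:\cX\to\cB$. An object of $\cB$ is a pair $(K,x)$ with $x\in M(K)$, and the slice over it is $\cP(K)$. For $S\in\cP(K)$, let $Y_S(x)$ be the fibre of $M(S\cup0)\to M(S)$ over the image of $x$.

Let $\Phi$ be the left Kan extension along $q$ of the constant one-point diagram. It is a covariant functor on $\cB$, with
\[
\Phi(K,x)=\big|\cX\times_{\cB}\cB_{/(K,x)}\big|\simeq\colim_{S\in\cP(K)^{\mathit{op}}}Y_S(x).
\]
Since left Kan extensions compose, $\pi$ is the map $\colim_{\cB}\Phi\to\colim_{\cB}*$.

\emph{Step 3: local constancy.} Let $\cB'\subset\cB$ be the full subcategory where $|K|\geq2$. We claim that $\Phi$ inverts every morphism of $\cB'$. It suffices to treat those that lie over an inclusion $L\subset L\cup i$, with $|L|\geq2$. Splitting the punctured cube $\cP(L\cup i)$ in the direction $i$ gives a pushout square
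\[
\begin{array}{ccc}
\displaystyle\colim_{S\in\cP(L)^{\mathit{op}}}Y_{S\cup i}(x)&\longrightarrow&Y_{i}(x)\\[2mm]
\big\downarrow&&\big\downarrow\\[1mm]
\Phi(L,x|_L)&\longrightarrow&\Phi(L\cup i,x).
\end{array}
\]
All the sets in the top row contain $i$, so we may root at $i$. Then $x$ is represented by a configuration in $\Conf_L$. Passing to homotopy orbits does not change fibres, so the diagram $S\mapsto Y_{S\cup i}(x)$ becomes $S\mapsto\R^n\setminus x(S)$. By Lemma \ref{conf}(2), the top map is an equivalence. Hence so is the bottom one.

\emph{Step 4: cofinality.} We show that $\cB'\subset\cB$ is cofinal. By \cite[4.1.3.1]{HTT}, we must check that $\cB'\times_{\cB}\cB_{b/}$ is weakly contractible for every $b\in\cB$. If $b\in\cB'$, this category has an initial object. Otherwise $b=(i,x)$, and it is the right fibration over $\cP(I\setminus i)$ whose fibre at $L$ is the fibre of $M(L\cup i)\to M(i)$ over $x$. Rooting at $i$ identifies this diagram with $L\mapsto\Conf_L$, and Lemma \ref{conf}(1) applies.

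\emph{Step 5: the fibres.} By Steps 3 and 4, $\Phi|_{\cB'}$ descends to a local system of spaces on $|\cB'|\simeq B$, whose total space is $X$. So the pullback of $\pi$ along $M(1,2)\to B$ is the fibration classified by
\[
x\longmapsto\Phi(\{1,2\},x)=\colim\big(Y_1(x)\leftarrow Y_{1,2}(x)\to Y_2(x)\big).
\]
The two outer spaces are contractible. The pullback is therefore the fibrewise unreduced suspension of $M(1,2,0)\to M(1,2)$. Rooting at $1$ identifies this last map with $S(\rho)_{hH}\to BH$. Thus the pullback of $\pi$ along $BH\simeq M(1,2)\to B$ is $(S^\rho)_{hH}\to BH$. By \eqref{zigzag}, $\pi$ is itself equivalent over $B$ to this map $BH\to B$.
\end{proof}

\section{Spherical representations}\label{s4}

This section is devoted to the following theorem, in which operads no longer appear.

\begin{thm}\label{list}
Let $H$ be a compact connected Lie group and let $\rho:H\to\SO(n)$, $n\geq2$, be a spherical representation with finite kernel. Then $\rho(H)$ is conjugate to a group in the table of Theorem \ref{main}.
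\end{thm}

\subsection{Reminder on $p$-compact groups}

A $p$-compact group $G$ is a loop space with finite mod $p$ homology whose classifying space $BG$ is $p$-complete. We use the following results.

\begin{itemize}
\item[\texttt{(P1)}] \cite[\S 8 and Theorem 9.7]{DW1} A connected $p$-compact group $G$ has a maximal torus $T_G$, through which every homomorphism from a $p$-completed torus factors up to conjugacy. Its Weyl group $W$ acts faithfully on $V=\pi_1(T_G)\otimes\Q$ as a finite reflection group, and $H^*(BG;\Z_p)\otimes\Q=\Q_p[V]^W$.

The degrees $d_i$ of the generators of this polynomial ring are the \emph{degrees} of $G$. Thus $\pi_*(BG)\otimes\Q$ has a basis in dimensions $2d_i$, and $|W|=\prod d_i$. The \emph{dimension} $\sum(2d_i-1)$ of $G$ equals $\dim V$ plus twice the number of reflections.

\item[\texttt{(P2)}] \cite[\S 5]{DW1}, \cite[Theorem 7.6]{DW2} For a finite $p$-group $A$ with a homomorphism to $T_G$, the corresponding component of $\Map(BA,BG)$ classifies a $p$-compact group, the centralizer of $A$. Its identity component $G_A$ has maximal torus $T_G$. The Weyl group of $G_A$ is generated by the reflections $s\in W$ whose singular set contains the image of $A$. This singular set is a subgroup of finite index in the group of $p$-power torsion points of $T_G$ fixed by $s$.

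For the completion of a compact connected Lie group, these centralizers are the completions of the usual ones \cite{DZ}.

\item[\texttt{(P3)}] (The Sullivan conjecture \cite{Car,Lan}.) For a finite $p$-group $A$ and a finite $A$-complex $Y$, we have $(Y^A)^\wedge_p\simeq(Y^\wedge_p)^{hA}$.

\item[\texttt{(P4)}] \cite[Theorem 1.1]{AG} A connected $2$-compact group is a product of the completion of a compact connected Lie group and of copies of $\mathrm{DI}(4)$. The Weyl group of the latter is the Shephard--Todd group $G_{24}$, with degrees $4,6,14$ and one conjugacy class of reflections.
\end{itemize}

\subsection{Roots and weights}

Fix $\rho$ as in Theorem \ref{list}, a map $BH\to B$ as in Definition \ref{spherical}, and a prime $p$. The fibration $H\to\Omega B\to S^n$ shows that $B^\wedge_p$ is the classifying space of a connected $p$-compact group, which we denote by $G$ in this section. Let $T$ be a maximal torus of $H$, with Weyl group $W_H$, and put $U=\pi_1(T)\otimes\Q_p$. By \texttt{(P1)}, we get a map $U\to V$. It is injective, because $H^*(BT;\Q)$ is a finite module over $H^*(B;\Q)$. We regard $U$ as a subspace of $V$. For $A\subset T$, let $H_A$ be the identity component of the centralizer of $A$ in $H$.

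\begin{lem}\label{degrees}
Let $A\subset T$ be a finite $p$-subgroup, and let $s=\dim\rho^A$. If $s>0$, the map between the classifying spaces of the centralizers of $A$ in $H^\wedge_p$ and in $G$ has fibre $(S^s)^\wedge_p$. The degrees of $G_A$ are obtained from those of $H_A$ by adjoining $(s+1)/2$ if $s$ is odd, and by replacing one degree $s/2$ with $s$ if $s$ is even and positive. They are the same if $s=0$. In all cases, $\dim G_A=\dim H_A+s$.
\end{lem}
\begin{proof}
The relevant fibre of $\Map(BA,BH^\wedge_p)\to\Map(BA,BG)$ is the space of sections of the pullback of $BH^\wedge_p\to BG$ to $BA$. By Definition \ref{spherical}, this is $((S^\rho)^\wedge_p)^{hA}$, which is $(S^s)^\wedge_p$ by \texttt{(P3)}. The other claims follow from the long exact sequence of homotopy groups tensored with $\Q$.
\end{proof}

A reflection determines a \emph{root line}, consisting of the linear forms that vanish on its mirror. A \emph{weight line} of $\rho$ is the line in $U^*$ spanned by a pair $\pm\mu$ of non-zero weights. Let $d=\dim\rho^T$.

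\begin{lem}\label{lines}
The number $d$ equals $\dim V-\dim U$ plus twice the number of reflections of $W$ that fix $U$ pointwise. The restrictions to $U$ of the root lines of the other reflections are, with multiplicities, the root lines of $W_H$ together with the weight lines of $\rho$.
\end{lem}
\begin{proof}
For a subspace $Y\subseteq U$, let $r_W(Y)$ and $r_H(Y)$ count the reflections of $W$ and of $W_H$ that fix $Y$ pointwise, and let $w(Y)$ count the weights of $\rho$ that vanish on $Y$. Take for $A$ the $p^k$-torsion of the $p$-adic subtorus defined by $Y$, with $k$ large. Then \texttt{(P2)} and Lemma \ref{degrees} give
\[
\dim V+2r_W(Y)=\dim U+2r_H(Y)+w(Y).
\]
The case $Y=U$ is the first claim. Subtracting it from the case of a hyperplane of $U$ gives the second.
\end{proof}

Until \S \ref{central}, we take $p=2$. If $H$ is trivial, Lemma \ref{degrees} shows that $n$ is odd and that $G$ has the single degree $(n+1)/2$. This is the order of a finite subgroup of $\Z_2^\times$, so $n=3$. For $n=2$, we conclude that $\rho(H)=\SO(2)$. For $n=3$, all the closed connected subgroups of $\SO(3)$ are in the table. From now on, $n\geq4$ and $H$ is non-trivial.

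\subsection{Even dimensions}

By Lemma \ref{degrees}, $U=V$ and $|W|=2|W_H|$. Every $W$-invariant is $W_H$-invariant, so $W_H$ is a subgroup of $W$ of index two. Being generated by reflections, it is the product of its intersections with the irreducible factors of $W$. So it contains all of these factors but one. By Lemma \ref{lines}, the weight lines of $\rho$ are the root lines of the $n/2$ reflections outside $W_H$. They span $V^*$, because $\rho$ has finite kernel. Hence $W$ is irreducible, and its rank is at least two.

Thus $W$ has two classes of reflections, one of which generates $W_H$. In $F_4$, each class generates a subgroup of index six. In $B_r$, the sign changes generate a subgroup of index $r!$. This leaves the pairs $(W,W_H)=(B_r,D_r)$ and $(G_2,A_2)$. In the first case, $n=2r$ and $\dim H=\dim\SO(2r)$, so $\rho(H)=\SO(n)$. In the second, $n=6$ and $H$ is locally isomorphic to $\SU(3)$, whose only non-trivial real representation of dimension six is $\C^3$.

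\subsection{Odd dimensions: simply connected groups}\label{sc}

Let $n=2m-1$, with $m\geq3$, and suppose that $H$ is simply connected. Then $G$ is simply connected, and $V$ is the sum of the spaces $V_j$ on which the irreducible factors $W_j$ of $W$ act. By Lemma \ref{degrees}, the degrees of $G$ are those of $H$ together with $m$. So $U$ is the kernel of a linear form $\lambda=\sum\lambda_j$. Let $N$ be the number of lines spanned by the elements of the orbit $W\lambda$. We say that $\lambda$ \emph{is a root} if it lies on a root line.

\begin{lem}\label{euler}
\begin{itemize}
\item[1.] If $\lambda$ is not a root, then $m=N$ and $d=1$. If it is a root, then $m=2N$ and $d=3$.
\item[2.] An element of $W$ that preserves $U$ acts on it as an element of $W_H$.
\item[3.] Every $\lambda_j$ is non-zero.
\end{itemize}
\end{lem}
\begin{proof}
The rational cohomology of $BH$ and of $B$ is even. So the Gysin sequence gives $\Q_2[U]^{W_H}=\Q_2[V]^W/(e)$, where the Euler class $e$ is a non-zero polynomial of degree $m$. In particular, every $W_H$-invariant is the restriction of a $W$-invariant. This proves (2).

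Let $P$ be a product of $N$ non-zero linear forms, one from each of our lines. A reflection changes the sign of $P$ if its root line is among these lines, and fixes $P$ otherwise. Put $a=2$ if $\lambda$ is a root, and $a=1$ if not. Then $P^a$ is an invariant that vanishes on $U$, so $e$ divides $P^a$. Conversely, $e$ vanishes on every $wU$, and an invariant vanishes to even order along a mirror. So $P^a$ divides $e$, and $m=aN$. The value of $d$ is given by Lemma \ref{lines}.

Suppose that $\lambda_j=0$, so that $V_j\subseteq U$. The root lines of $W$ that do not vanish on $V_j$ are those of $W_j$. By (2), they restrict to distinct root lines of $W_H$. By Lemma \ref{lines}, every weight of $\rho$ then vanishes on $V_j$. This is impossible, as $\rho$ has finite kernel.
\end{proof}

Since $m$ is a degree of $W$, the orbit of $\lambda$ must be small. We list the small orbits, in the standard coordinates $x_i$ and up to scalars and automorphisms of the reflection group.

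\begin{lem}\label{orbits}
Let $W$ be an irreducible Weyl group or $G_{24}$, let $h$ be its largest degree, and let $\lambda\neq0$.
\begin{itemize}
\item[1.] We have $|W\lambda|\geq h$. Equality holds only for $(A_r,x_1)$, for $(B_r,x_1)$, and for the roots of $G_2$.
\item[2.] Suppose that the rank is at least three, that $N\leq h$, and that $2N\leq h$ if $\lambda$ is a root. Then $(W,\lambda)$ is one of
\[
(A_r,x_1),\quad(D_r,x_1),\quad(B_r,x_1),\quad(B_3,x_1+x_2+x_3),\quad(B_4,x_1+x_2+x_3+x_4).
\]
\end{itemize}
\end{lem}
\begin{proof}
The stabilizer of $\lambda$ is a proper parabolic subgroup, of index at most $2N$. In ranks one and two, (1) is immediate. In rank at least three, we list the proper parabolic subgroups of index at most $2h$. They are the stabilizers of the vectors in (2), where $D_3=A_3$ is allowed, together with:
\begin{itemize}
\item[$\diamond$] $A_1\times A_2\subset A_4$, of index $10$, with $N=10$ and $h=5$;
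\item[$\diamond$] $A_4\subset D_5$, of index $16$, with $N=16$ and $h=8$;
\item[$\diamond$] $A_1\times A_1\subset B_3$ and $B_3,C_3\subset F_4$, of index $2h$, for which $\lambda$ is a root and $N=h$.
\end{itemize}
There are none in $E_6$, $E_7$, $E_8$ and $G_{24}$, where the least indices are $27,56,240,42$ and $h=12,18,30,14$. Both claims can be read from this list.
\end{proof}

We now go through the cases. We use that $\pi_i(H)\otimes\Z_2\to\pi_i(G)$ is an isomorphism for $i\leq n-2$, and that $\pi_4(\SU(2))=\Z/2$ whereas $\pi_4(G_2)=0$.

\paragraph{The group $H$ has rank one.} Here $H=\SU(2)$. By \texttt{(P4)}, $G$ is the completion of $\SU(3)$, $\Sy(2)$ or $G_2$, with $n=5$, $7$ or $11$. The last case is excluded by $\pi_4$. In the other two, $H^4(BG;\Z_2)\to H^4(BH;\Z_2)$ is an isomorphism. Hence the $2$-adic cocharacter $T^\wedge_2\to T_G$ is not divisible by two, and $z=-1\in H$ has non-trivial image in $T_G$. Recall that $\HH$ is the only non-zero real representation of $H$ of dimension less than eight on which $z$ acts as $-1$.

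In $\SU(3)$, the centralizer of an involution has dimension four. By Lemma \ref{degrees}, $\dim\rho^z=1$. So $\rho=\C^2\oplus\R$.

In $\Sy(2)$, write the cocharacter as $(a,b)$. The isomorphism on $H^4$ says that $a^2+b^2$ is odd, so we may assume that $a$ is odd and $b$ is even. Then $z$ maps to $(-1,1)$, and an element $y\in T$ of order four maps to $(\pm i,\pm1)$. Their centralizers have dimensions six and four in $G$, and three and one in $H$. Hence $\dim\rho^z=\dim\rho^y=3$, and $\rho=\HH\oplus\R^3$ with trivial action on $\R^3$.

\paragraph{The group $H$ has rank at least two, and $W$ is irreducible.} By Lemma \ref{euler}(1), we are in one of the five cases of Lemma \ref{orbits}(2).

\begin{itemize}
\item $(A_r,x_1)$. Here $n=2r+1$ and $d=1$. The degrees of $H$ are $2,3,\dots,r$, so $H=\SU(r)$. Its non-trivial real representations of dimension $2r+1$ are $\C^r\oplus\R$ and, for $r=4$, also $\R^6\oplus\R^3$. The latter has $d=3$.

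\item $(D_r,x_1)$. Here $n=2r-1$, and the degrees of $H$ are $2,4,\dots,2r-2$. So $\dim H=\dim\SO(n)$, and $\rho(H)=\SO(n)$.

\item $(B_3,x_1+x_2+x_3)$. Here $n=7$, and the degrees of $H$ are $2,6$. So $H=G_2$, with its representation of dimension seven.

\item $(B_4,x_1+x_2+x_3+x_4)$. Here $n=15$, $d=1$, and $H$ is $\Spin(7)$ or $\Sy(3)$. The non-trivial irreducible real representations of dimension at most $15$ have dimensions $7$ and $8$ for $\Spin(7)$, and $12$ and $14$ for $\Sy(3)$. Their zero weights have multiplicities $1,0,0,2$. The only possibility is $\Spin(7)$ acting on $\R^7\oplus\R^8$.

\item $(B_r,x_1)$. Here $n=4r-1$, $d=3$, and $G$ is the completion of $\Sy(r)$ or $\Spin(2r+1)$. By Lemma \ref{euler}(2) and a comparison of orders, $W_H$ is the group $B_{r-1}$ acting on $x_2,\dots,x_r$. Let $\alpha_j$ be a root of $H$ on the line of $x_j$. By Lemma \ref{lines}, the weight lines of $\rho$ are the lines of the $\alpha_j$, each taken twice.

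We claim that the $\alpha_j$ are long roots. Let $A$ be the $2^k$-torsion of the subtorus $x_1=x_2=0$, with $k$ large. Then $H_A$ has the roots $\pm\alpha_2$, and $\dim\rho^A=7$. The group $G_A$ is the completion of a Levi subgroup of type $B_2$, which contains long roots. So $G_A\to G$ is an isomorphism on $\pi_3$. By Lemma \ref{degrees}, $H_A\to G_A$ and $H\to G$ are $2$-adic isomorphisms on $\pi_3$ as well. Hence so is $H_A\to H$. If $\alpha_2$ were short, this map would be multiplication by two, which proves the claim.

Thus $H=\Sy(r-1)$, with roots $\alpha_j=2\varepsilon_j$ and $\pm\varepsilon_j\pm\varepsilon_l$. If $c\varepsilon_j$ were a weight of $\rho$ with $c\geq2$, then so would be $(c-1)\varepsilon_j+\varepsilon_l$, which is on no weight line. So $\rho$ has the weights of $\HH^{r-1}\oplus\R^3$, and is isomorphic to it.
\end{itemize}

\paragraph{The group $W$ is reducible.} By Lemma \ref{euler}(3), $\lambda$ is not a root. So $d=1$ and
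\[
m=N=\frac1\epsilon\prod_j|W_j\lambda_j|,
\]
where $\epsilon=2$ if $-\lambda\in W\lambda$, and $\epsilon=1$ otherwise. Every factor of the product is at least two. Number the factors so that $m$ is a degree of $W_1$. Then $|W_1\lambda_1|\leq m\leq h(W_1)$, and Lemma \ref{orbits}(1) forces equality. It follows that $\epsilon=2$ and $W=W_1\times A_1$. As $-\lambda_1\in W_1\lambda_1$ and $m\geq3$, the group $W_1$ is $G_2$ or $B_r$, with $r\geq2$.

In the first case, $n=11$, $H=\SU(2)\times\SU(2)$, and $G$ is the completion of $G_2\times\SU(2)$. This is excluded by $\pi_4$.

In the second case, $n=4r-1$ and $\lambda=x_1-y$, where $y$ is a coordinate for $A_1$. We use $x_1,\dots,x_r$ as coordinates on $U$. By Lemma \ref{euler}(2) and a comparison of orders, $W_H=A_1\times B_{r-1}$, where $A_1$ changes the sign of $x_1$. By Lemma \ref{lines}, the weight lines of $\rho$ are those of $x_1$ and of $x_1\pm x_j$ for $j\geq2$, each taken once.

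Let $\beta$ and $\alpha_j$ be roots of $H$ on the lines of $x_1$ and $x_j$. The weights proportional to $\beta$, zero included, belong to a non-trivial three-dimensional representation of the corresponding $\SU(2)$. So they are $0$ and $\pm\beta$. The remaining weights in the plane of $\beta$ and $\alpha_j$ are $\pm s\beta\pm t\alpha_j$, for some rational numbers $s,t>0$. Considering root strings, we see that $(s-1)\beta+t\alpha_j$ and $s\beta+(t-1)\alpha_j$ are weights too. This forces first $s=\frac12$ and then $t=\frac12$. So $\alpha_j/2$ is a weight of the second factor of $H$, which means that this factor is $\Sy(r-1)$ with long roots $\alpha_j$. Therefore $\rho$ has the weights of the representation $\HH^{r-1}\oplus\mathrm{Im}\,\HH$ of $\Sy(1)\times\Sy(r-1)$, and is isomorphic to it.

\subsection{Odd dimensions: central tori}\label{central}

Let $n\geq5$ be odd, and let $H$ be arbitrary. Let $H'$ be the universal cover of its commutator subgroup. The map $BH\to B$ is an isomorphism on $\pi_2$, so its pullback to the $2$-connected cover $B'$ of $B$ is a map $BH'\to B'$. Since $BH'\times_{B'}BH'\simeq BH'\times_BBH$, the restriction of $\rho$ to $H'$ is spherical. By \S \ref{sc}, $\rho(H')$ is in the table.

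Now $\rho(H)=\rho(H')\cdot\rho(Z)$, where $Z$ is the connected centre of $H$. Suppose that $Z\neq1$. Among the semisimple groups of the table, only $\SU(r)$ and $\Sy(r-1)$ have an infinite centralizer in $\SO(n)$. For $\SU(r)$, the centralizer has rank one, so $\rho(H)$ is conjugate to $\Un(r)$.

For $\Sy(r-1)$, the identity component of the centralizer is $\Sy(1)\times\SO(3)$. After conjugation, $\rho(Z)$ lies in its standard maximal torus. The weights of $\rho$ are then
\[
\pm\varepsilon_j\pm f\quad(2\leq j\leq r),\qquad\pm g,\qquad0,
\]
where $f$ and $g$ are characters of $Z$. If $g=\pm2f$, then $\rho(H)$ is conjugate to $\Sy(r-1)\cdot\Un(1)$.

Otherwise, $g$ and $2f$ have different kernels. So there are a prime $p$ and an element $t\in Z$ of $p$-power order that lies in exactly one of the two kernels. We work at this prime. Let $A$ be the image in $T$ of the $p^2$-torsion of the subtorus $\ker\varepsilon_2$ of the maximal torus of $\Sy(r-1)$. Then $H_A$ has the roots $\pm2\varepsilon_2$, and $\dim\rho^A=7$. By Lemma \ref{degrees}, the Weyl group of $G_A$ has order $2\cdot4=8$.

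Let $u=\mathrm{diag}(f(t),1,\dots,1)\in\Sy(r-1)$, and let $A'\subset T$ be generated by $A$ and $ut$. The weights trivial on $A'$ are $0$, $\pm(\varepsilon_2-f)$, and exactly one of the pairs $\pm(\varepsilon_2+f)$ and $\pm g$. So $\dim\rho^{A'}=5$, and $3$ is a degree of $G_{A'}$. But by \texttt{(P2)}, the Weyl group of $G_{A'}$ is a subgroup of that of $G_A$, whose order is $8$. This contradiction completes the proof of Theorem \ref{list}. \hfill$\square$

\subsection{The proof of the classification theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Conditions (a) and (b) are equivalent by Proposition \ref{red1}. The last column of the table shows that (e) implies (d). Corollary \ref{exists} shows that (d) implies (c), and (c) implies (a) by definition. Finally, (a) implies (e): this is trivial for $n=1$, and follows from Theorems \ref{fibration} and \ref{list} for $n\geq2$.
\end{proof}

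\section{Cyclic structures one prime at a time}\label{s5}

We prove Theorem \ref{local}. Let $n\geq3$, let $\F$ be $\F_p$ or $\Q$, and write $Y^\wedge$ for the $\F$-completion of $Y$.

\subsection{The obstruction}

Suppose that $E_n^\wedge$ is homotopy cyclic. The construction of Proposition \ref{red2} gives a diagram $M$ that satisfies \texttt{(R)} with $\Conf_L^\wedge$ in place of $(\Conf_L)_{hH}$. Since $n\geq3$, the spaces $\Conf_L$ and $\R^n\setminus x(S)$ are simply connected and of finite type. So completion preserves their $\F$-homology and the fibrations that relate them \cite[II.5.1]{BK}. The proof of Lemma \ref{conf}(1) uses only natural maps and natural homotopies, so it applies to the completed diagram. In Lemma \ref{conf}(2), the colimit of the completed diagram is $\F$-acyclic.

We follow the proof of Proposition \ref{red3}. By Step 1, $X$ is contractible. The space $B$ is simply connected, being a colimit of simply connected spaces over a contractible poset. Steps 2 and 4 are unchanged. Steps 3 and 5 show that $\Phi$ takes the morphisms of $\cB'$ to $\F$-homology equivalences, and that its value over a two-element set is the suspension of $(S^{n-1})^\wedge$.

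Compose $\Phi|_{\cB'}$ with localization with respect to $\F$-homology. The result is a local system on $B$ with fibre $(S^n)^\wedge$. Its total space has the $\F$-homology of $X$, and so is $\F$-acyclic. Completing this fibration gives
\[
(S^n)^\wedge\simeq\Omega(B^\wedge).
\]
For $\F=\Q$, Hopf's theorem on the cohomology of H-spaces shows that $n$ is odd. For $\F=\F_p$, we have a connected $p$-compact group with the cohomology of $S^n$. By \texttt{(P1)}, $n=2m-1$, where $m$ is the order of a finite subgroup of $\Z_p^\times$. This is the condition of Theorem \ref{local}.

\subsection{The models}

Let $n=2m-1$ satisfy the condition of the theorem. The case $p=2$ follows from Corollary \ref{unframed}, so we assume that $2$ is invertible in $\F$. We first find a simply connected space $B_0$ and a map $B_0\to B\SO(2m)^\wedge$ such that $H^*(B_0;\F)$ is the polynomial ring on the Euler class.

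For $\F=\Q$, take the factor $K(\Q,2m)$ of $B\SO(2m)^\wedge$ that corresponds to the Euler class. For $\F=\F_p$, we use Sullivan's delooping of the sphere \cite{Sul}. Let $\mu_m\subset\Z_p^\times$ be the group of $m$-th roots of unity, let $\Pi=\Z/p^\infty\rtimes\mu_m$, and let $B_0=B\Pi^\wedge$. This space is simply connected, and its cohomology is $\F_p[t]^{\mu_m}=\F_p[t^m]$, where $t$ has degree two. Inducing the standard character of $\Z/p^\infty$ gives a representation $\Pi\to\Un(m)\subset\SO(2m)$. Its Euler class is $\prod_{\zeta\in\mu_m}\zeta t=\pm t^m$, as required.

Now let $B$ be the pullback of $B_0$ along $B\SO(2m)\to B\SO(2m)^\wedge$. The fibre of this map is $\F$-acyclic. It is also simply connected, because $\pi_2(B\SO(2m)^\wedge)=0$. Hence $B$ is simply connected and carries an oriented vector bundle of rank $2m$ whose Euler class freely generates $H^*(B;\F)$. By the Gysin sequence, the total space of the sphere bundle is $\F$-acyclic. It is simply connected, so its loop space is $\F$-acyclic too.

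Realize $B\to B\SO(2m)$ by a homomorphism of topological groups $G\to\SO(2m)$, for instance with Kan's loop group, and form the two-coloured cyclic operad $\cO_G$. By \eqref{stab}, the group $\widetilde H$ is $\F$-acyclic. Proposition \ref{compare}, applied to the trivial subgroup, connects $E_n$ to $\cD(\widetilde G)$ by $\F$-homology equivalences. Therefore the underlying operad of $\cO_G^\wedge$ is equivalent to $E_n^\wedge$. This proves Theorem \ref{local}. \hfill$\square$

\section*{Conclusion and further study}

The following table collects the answers.
\begin{center}
{\small
\begin{tabular}{lll}
\toprule
\textsc{Operad} & \textsc{Homotopy cyclic exactly when} & \\
\midrule
$E_n$ & $n=1$ or $n=3$ & Corollary \ref{unframed}\\
$E_n^H$, with $H\subseteq\SO(n)$ closed, connected & $S^n=G/H$ for a linear action & Theorem \ref{main}\\
$(E_n)^\wedge_2$, with $n\geq3$ & $n=3$ & Theorem \ref{local}\\
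$(E_n)^\wedge_p$, with $n\geq3$ and $p$ odd & $n$ is odd and $n+1$ divides $2p-2$ & Theorem \ref{local}\\
$(E_n)_\Q$, with $n\geq3$ & $n$ is odd & Theorem \ref{local}\\
\bottomrule
\end{tabular}}
\end{center}

We have decided the existence of cyclic structures, but not their uniqueness. Each cyclic structure on $E_3$ determines a delooping of $S^3$, and Rector \cite{Rec} showed that there are uncountably many deloopings. We do not know which of them arise in this way. It would also be interesting to treat disconnected structure groups, and to identify the modular operad generated by the cyclic model of $E_3$.

\end{document}
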